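\documentclass[12pt]{amsart}
\usepackage[top=30truemm,bottom=30truemm,left=25truemm,right=25truemm]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathtools,esint}
\usepackage[colorlinks]{hyperref}
\usepackage[nameinlink,capitalize,noabbrev]{cleveref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{conjecture}{Conjecture}[section]
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\mm}{\mathfrak m}
\newcommand{\cc}{\mathfrak c}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[The Chern-Ricci flow with semiample canonical bundle]
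{Diameter estimates and convergence of the Chern-Ricci flow on K\"ahler manifolds with semiample canonical bundle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove uniform diameter, volume, Sobolev and Green function estimates for the normalized Chern-Ricci flow on a compact K\"ahler manifold with semiample canonical bundle. The initial Hermitian metric, the dimension and the Kodaira dimension are arbitrary, so the flow may collapse. Every Gromov-Hausdorff limit is a quotient of the canonical model. The flow converges, and we identify the limit, when the Kodaira dimension is one, and when the manifold is of general type and its canonical model has isolated singularities. The main analytic result is a H\"older estimate for the potential which is uniform in time and holds across the singular fibers. Its proof requires no estimate of the torsion.
\end{abstract}

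\maketitle

\section{Introduction}

In the analytic Minimal Model Program of Song and Tian \cite{ST07,ST12}, the K\"ahler-Ricci flow deforms a minimal model, as a metric space, to its canonical model. Even the boundedness of the diameter is hard to prove, because the flow degenerates along the singular fibers of the Iitaka fibration and usually collapses. For semiample canonical bundle this bound is due to Jian--Song \cite{JS22}. Guo--Phong--Song--Sturm \cite{GPSS24,GPSS23} later derived it, along with volume estimates and Sobolev inequalities, from general bounds for Green functions. Gromov-Hausdorff convergence was proved by Wang \cite{Wang18} for manifolds of general type, by Song--Tian--Zhang \cite{STZ19} and Li--Tosatti \cite{LT23} in Kodaira dimension one, and by Lee--Tosatti--Zhang \cite{LTZ26} in general.

This paper studies the same questions for the Chern-Ricci flow of Gill \cite{Gill11} and Tosatti--Weinkove \cite{TW15}. In normalized form it reads
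\begin{equation}\label{eq:CRF}
\frac{\partial}{\partial t}\omega_t=-\Ric^C(\omega_t)-\omega_t,\qquad \omega_t|_{t=0}=\omega_0,
\end{equation}
where $\omega_0$ is a Hermitian metric on a compact complex manifold $X^n$ and $\Ric^C$ is the Chern-Ricci form. The solution is immortal exactly when $K_X$ is nef \cite{TW15,TWY15}. If $X$ is K\"ahler, the abundance conjecture, which is known for $n\le3$, predicts that $K_X$ is then semiample. In that case there is a holomorphic fibration $f:X\to Y\subset\PP^N$ onto the canonical model, whose dimension $m$ is the Kodaira dimension of $X$. Let $D\subset Y$ be the union of the singular points of $Y$ and the critical values of $f$. On $Y^\circ=Y\setminus D$ one has the twisted K\"ahler-Einstein metric $\omega_{can}$ of Song--Tian, which satisfies $\Ric(\omega_{can})=-\omega_{can}+\omega_{WP}$. Here $\omega_{WP}\ge0$ is the Weil-Petersson form, and it vanishes when $m=n$. Tosatti and Weinkove proposed the following.

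\begin{conjecture}[{\cite[Conjectures 4.1 and 4.4]{TW22}}]\label{conj}
Suppose that either
\begin{enumerate}
\item[(a)] $K_X$ is nef and big, and $\omega_0$ is any Hermitian metric; or
\item[(b)] $X$ is a minimal K\"ahler surface of Kodaira dimension one, and $\omega_0$ is Gauduchon.
\end{enumerate}
Then $\diam(X,\omega_t)\le C$, and $(X,\omega_t)$ converges in the Gromov-Hausdorff topology to the metric completion of $(Y^\circ,\omega_{can})$.
\end{conjecture}

In case (a), Gill \cite{Gill13} proved smooth convergence away from the null locus of $K_X$. Sun proved the conjecture when $X$ is K\"ahler and $\omega_0$ is closed near the null locus \cite{Sun26a}, and then for every $\omega_0$ when $n=2$ \cite{Sun26b}. For collapsing flows, Tosatti--Weinkove--Yang \cite{TWY15} treated Gauduchon metrics on elliptic bundles over curves, which have no singular fibers. The collapsing problem for general Hermitian metrics is raised in the introduction of \cite{Sun26a}.

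Our main result covers all dimensions, all Kodaira dimensions and all initial metrics. We write $d_t$ for the distance of $\omega_t$ and $d_Y$ for the Fubini-Study distance, and we set $V_t=\int_X\omega_t^n$ and $\mm_t=V_t^{-1}\omega_t^n$. Let $G_t$ be the Green function of the Riemannian Laplacian $\Delta_{g_t}$, normalized by $\Delta_{g_t}G_t(x,\cdot)\,\mm_t=\mm_t-\delta_x$ and $\int_XG_t(x,\cdot)\,\mm_t=0$.

\begin{theorem}\label{thm:main}
Let $X$ be a compact K\"ahler manifold with $K_X$ semiample, let $\omega_0$ be an arbitrary Hermitian metric on $X$, and let $\omega_t$ solve \eqref{eq:CRF}. There are constants $C,\alpha,\eps>0$, independent of $t\ge0$, with the following properties.
\begin{enumerate}
\item We have $d_t\le Cd_0^{\alpha}$. For all $x\in X$ and $0<r\le1$,
\[
\diam(X,\omega_t)\le C,\qquad \mm_t\big(B_{\omega_t}(x,r)\big)\ge C^{-1}r^{2n/\alpha}.
\]
\item For every $u\in C^\infty(X)$ with $\int_Xu\,\mm_t=0$,
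\[
\Big(\int_X|u|^{2+2\eps}\,\mm_t\Big)^{\frac1{1+\eps}}\le C\int_X|\nabla u|^2_{\omega_t}\,\mm_t.
\]
Moreover $G_t\ge-C$ and $\sup_x\int_X|G_t(x,\cdot)|^{1+\eps}\,\mm_t\le C$.
\item Every sequence of times tending to infinity has a subsequence along which $d_t(x,x')$ converges uniformly to $d(f(x),f(x'))$, where $d$ is a pseudo-distance on $Y$ with $d\le Cd_Y^\alpha$. In particular, every Gromov-Hausdorff limit at infinite time is a quotient of $Y$.
\end{enumerate}
\end{theorem}

The next theorem identifies the limit.

\begin{theorem}\label{thm:GH}
Assume the hypotheses of \cref{thm:main}.
\begin{enumerate}
\item If $m=1$, then $(X,\omega_t)$ converges in the Gromov-Hausdorff topology to the metric completion of $(Y^\circ,\omega_\infty)$, which is homeomorphic to $Y$. The metric $\omega_\infty$ is uniformly equivalent to $\omega_{can}$ and satisfies
\[
\Ric(\omega_\infty)=-\omega_\infty+\omega_{WP}+\sqrt{-1}\partial\bar\partial\log\cc,
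\]
where $\cc$ is the function on $Y^\circ$ defined from $\omega_0$ by \eqref{eq:fiber-CY}. If $n=2$ and $\omega_0$ is Gauduchon, then $\omega_\infty=\omega_{can}$.
\item If $m=n$, then each eigenvalue of $\Delta_{g_t}$ converges to the corresponding eigenvalue of the Friedrichs Laplacian of $(Y^\circ,\omega_{can})$. If in addition $Y$ has isolated singularities, then $(X,\omega_t)$ converges in the Gromov-Hausdorff topology to the metric completion of $(Y^\circ,\omega_{can})$.
\end{enumerate}
\end{theorem}

Thus case (b) of \cref{conj} holds, and it extends to all dimensions and all Hermitian metrics with $\omega_\infty$ in place of $\omega_{can}$. The main theorem of \cite{Sun26b} is the case $m=n=2$.

The proof in \cite{Sun26b} adapts the Green function method by absorbing the torsion terms. The torsion estimate behind it uses both $n=2$ and the absence of collapsing. We proceed in the opposite order. We first prove that the potential is uniformly H\"older continuous, and we deduce the Green function estimates at the very end. The H\"older estimate is elliptic and applies to any Calabi-Yau fibration.

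\begin{theorem}\label{thm:holder}
Let $X^n$ be a compact K\"ahler manifold and let $f:X\to Y\subset\PP^N$ be a holomorphic map with connected fibers onto a normal variety of dimension $m\ge1$. Assume that a positive multiple of $K_X$ is the pullback of a line bundle on $Y$. Let $\chi=f^*\omega_Y$, where $\omega_Y$ is a positive multiple of the Fubini-Study form, and let $\omega_0$ be a Hermitian metric on $X$. Given $p>1$ and $K>0$, there are $C,\alpha>0$ with the following property. If $0<\eta\le1$ and $\varphi\in C^\infty(X)$ satisfies
\[
\omega:=\chi+\eta\omega_0+\sqrt{-1}\partial\bar\partial\varphi>0,\qquad \sup_X\varphi=0,\qquad
\Big\|\frac{\omega^n}{\eta^{n-m}\omega_0^n}\Big\|_{L^p(\omega_0^n)}\le K,
\]
then $\|\varphi\|_{C^\alpha(X,\omega_0)}\le C$.
\end{theorem}

For fixed $\eta$, estimates of this kind go back to Ko{\l}odziej \cite{Kol08}; see \cite{DDG14,KN19} for the approach through Demailly's regularization. Regularization loses positivity, and the reference form has only $\eta\omega_0$ to spare. If one restores positivity by scaling $\varphi$ towards a constant, one only controls $\varphi$ at scales below $e^{-C/\eta}$. We interpolate instead with a H\"older continuous $\chi$-plurisubharmonic function $\psi$ satisfying
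\begin{equation}\label{eq:intro-key}
0\le\varphi-\psi\le C\eta(1+|\log\eta|),
\end{equation}
and then the loss is polynomial in $\eta$. The construction of $\psi$ has three ingredients.

The first is a Skoda estimate on the smooth fibers of a holomorphic map, with a loss that is only logarithmic in the distance to the discriminant (\cref{lem:skoda}). Related estimates for one-parameter families are due to Li \cite{Li20}, Di Nezza--Guedj--Guenancia \cite{DGG23} and Cao \cite{Cao26}. Our argument works over a base of any dimension and needs no semistable model.

The second concerns pseudoconvex open sets which are unions of fibers. If such a set contains a ball of radius $s$, then it contains a neighborhood of size $s^C$ of the whole fiber through the center (\cref{prop:izumi}). This is an analogue of Izumi's inequality \cite{Iz85}. It follows by applying the first ingredient to the logarithm of the boundary distance.

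The third is a H\"older estimate on the singular base (\cref{prop:base}). For the potential of $\omega_{can}$ this is \cite[Theorem 3.1]{LTZ26}, which follows Guo--Ko{\l}odziej--Song--Sturm \cite{GKSS25} and depends on a Ricci lower bound. No curvature bound is available for $\psi$. We solve a $\bar\partial$-equation on the Hartogs domain of $\psi$, at a scale selected by the pigeonhole principle.

To pass from potentials to distances we use an argument of Li \cite{Li21}. H\"older bounds for the distance functions also underlie the recent work of Jian--Song \cite{JS26} on finite time singularities of the K\"ahler-Ricci flow. To identify the limit when $m=1$ we need a lower bound for $\omega_t$ away from the singular fibers. The K\"ahler proof uses the parabolic Schwarz lemma, whose absence in the Hermitian case is noted in \cite{TW22}. We replace it by a small perturbation argument at the scale of the fibers.

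\begin{remark}
When $D$ has positive dimension, we do not claim that the limit in \cref{thm:main}(3) is unique or equal to a metric completion. Near $f^{-1}(D)$ our estimates bound distances only from above.
\end{remark}

\Cref{sec:prelim} contains the stability and regularization lemmas and the basic bounds for the flow. The estimates along the fibers are proved in \cref{sec:fibers}, and \cref{thm:holder} in \cref{sec:holder}. We deduce \cref{thm:main} in \cref{sec:end} and \cref{thm:GH} in \cref{sec:limit}.

\section{Preliminaries}\label{sec:prelim}

We write $dd^c=\sqrt{-1}\partial\bar\partial$. A quasi-plurisubharmonic function $u$ is \emph{$\theta$-psh} if $\theta+dd^cu\ge0$; the smooth form $\theta$ need not be closed. Constants denoted by $C$ are independent of $\eta$, of $t$, and of the functions being estimated.

We use the {\L}ojasiewicz inequality several times, in particular in the following form. Let $F:W\to\PP^N$ be a holomorphic map from a compact complex manifold, and let $S\subset F(W)$ be a nonempty subvariety. For any $x,x'\in W$ there are $x_1,x_1'\in W$ with $F(x_1)=F(x_1')\in S$ and
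\begin{equation}\label{eq:loj}
d(x,x_1)+d(x',x_1')\le C\big(d(F(x),F(x'))+d(F(x),S)\big)^{1/C}.
\end{equation}

Let $f:X\to Y$ be as in \cref{thm:holder}, with $D$ and $Y^\circ$ defined as before. Put $k=n-m$, $X^\circ=f^{-1}(Y^\circ)$, $X_y=f^{-1}(y)$ and $\theta_\eta=\chi+\eta\omega_0$. Fix a K\"ahler form $\omega_X$ and $\Lambda\ge1$ with
\[
\int_{X_y}\omega_X^k=1\quad(y\in Y^\circ),\qquad \Lambda^{-1}\omega_X\le\omega_0\le\Lambda\omega_X .
\]
Balls $B(x,r)$ in $X$ refer to $\omega_X$. A $\chi$-psh function is constant on the fibers of $f$, so we also regard it as an upper semicontinuous function on $Y$.

Choose a smooth volume form $\Omega$ on $X$ with $dd^c\log\Omega=f^*\beta_Y$, where $\beta_Y$ is a smooth form on $Y$, and write $|E|=\int_E\Omega$. On $Y^\circ$ the volume form $\mu=f_*\Omega$ satisfies
\begin{equation}\label{eq:WP}
\Ric(\mu):=-dd^c\log\mu=-\beta_Y+\omega_{WP}\ge-A\omega_Y
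\end{equation}
for some $A>0$, because $\omega_{WP}\ge0$; see \cite{ST12} or \cite[Section 5]{Tos18}. We will use the uniform version of Yau's theorem for collapsing K\"ahler classes.

\begin{theorem}[{\cite{Yau78,DP10,EGZ08,GPT23}}]\label{thm:DP}
Let $q>1$, $0<\eta\le1$, and let $g\ge1$ be a smooth function with $\|g\|_{L^q}\le K$. There are a constant $c$ and a K\"ahler metric $\chi+\Lambda^{-1}\eta\omega_X+dd^cv$ with volume form $c\,\eta^kg\,\Omega$, such that $C^{-1}\le c\le C$ and $-C\le v\le0$. Here $C$ depends on $q$ and $K$ but not on $\eta$ or $g$.
\end{theorem}

The volume bound in \cref{thm:holder} will enter only through boundedness and the following property.

\begin{definition}
A bounded function $u$ on $X$ is \emph{$\theta$-stable with constant $Q\ge2$} if, for every $0<\eps\le1/Q$ and every $\theta$-psh function $w$,
\[
|\{w\ge u+\eps\}|\le\eps^Q\quad\Longrightarrow\quad w\le u+Q\eps\ \text{ on }X.
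\]
\end{definition}

The next lemma is a form of Ko{\l}odziej's stability estimate. We prove it by comparison with an auxiliary equation, in the spirit of \cite{GPT23,GL23}.

\begin{lemma}\label{lem:stable}
The function $\varphi$ in \cref{thm:holder} satisfies $|\varphi|\le C$ and is $\theta_\eta$-stable with a uniform constant.
\end{lemma}

\begin{proof}
Write $\omega^n=\eta^kh\,\Omega$ and fix $1<q<p$. Let $\eps\le1/Q$, and let $E$ be a compact set with $|E|\le\eps^Q$. If $Q$ is large, H\"older's inequality gives $\|h\mathbf 1_E\|_{L^q}\le\eps^{n+1}$. So there is a smooth $g\ge1$ with $\|g\|_{L^q}\le C$ and $g\ge\eps^{-n-1}h$ on $E$. Let $v$ and $c$ be given by \cref{thm:DP}.

Let $w$ be $\theta_\eta$-psh and let $x_0$ be a maximum point of $(1-\eps)w+\eps v-\varphi$. At $x_0$ we have $dd^c(\varphi-\eps v)\ge-(1-\eps)\theta_\eta$, and therefore
\[
\omega\ge\eps(\theta_\eta+dd^cv)\ge\eps(\chi+\Lambda^{-1}\eta\omega_X+dd^cv).
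\]
Hence $h(x_0)\ge c\,\eps^ng(x_0)$. For large $Q$ this forces $x_0\notin E$.

First take $\eps=1/Q$, $w=0$ and $E=\{\varphi\le-M\}$. Since $\varphi$ is $C\omega_X$-psh with supremum zero, its $L^1$ norm is bounded, so $|E|\le\eps^Q$ for a uniform $M$. We obtain $\eps v-\varphi\le M$, and thus $\varphi\ge-C$. Next let $w$ be as in the definition and take $E=\{w\ge\varphi+\eps\}$. We obtain $(1-\eps)(w-\varphi)+\eps(v-\varphi)\le C\eps$ on $X$, and thus $w\le\varphi+C\eps$. It remains to increase $Q$.
\end{proof}

We record three standard facts in the form needed below. The second is Oka's lemma. The third is a version of Demailly's Kiselman-Legendre transform \cite{Dem94,DDG14}.

\begin{lemma}\label{lem:reg}
Let $(W,\omega_W)$ be a compact K\"ahler manifold.
\begin{enumerate}
\item If $u$ is $K\omega_W$-psh and $|u|\le K$ on a fixed neighborhood of a compact set $E$, then $\int_E\big(\sup_{B(x,r)}u-u(x)\big)\le C_Kr^{1/2}$ for small $r$.
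\item Let $U\subsetneq W$ be open and locally pseudoconvex, and set
\[
\delta_U=\min\{d(\cdot,W\setminus U),e^{-1}\}.
\]
There is a continuous $C\omega_W$-psh function $u$ on $U$ with $|u+\log\delta_U|\le C$, where $C$ is independent of $U$.
\item Let $\|\theta\|_{C^1}\le K$, let $\varphi$ be smooth and $\theta$-psh, and let $0<\delta\le c$ be small. Set
\[
\varphi_{\delta,c}(x)=\inf_{0<s\le\delta}\Big(\sup_{B(x,s)}\varphi+c\log\frac\delta s\Big).
\]
There is a continuous $(\theta+C_Kc\,\omega_W)$-psh function $\Phi$ with $|\Phi-\varphi_{\delta,c}|\le C_Kc$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) In a chart, the sub-mean value inequality and the bound on $u$ give $\sup_{B(x,r)}u\le\fint_{B(x,\sqrt r)}u+C\sqrt r$. The claim follows because $\nabla u$ is locally bounded in $L^1$.

For (2) and (3), fix coordinate balls $B_i\Subset B_i'\Subset B_i''$ such that the $B_i$ cover $W$. Choose smooth functions $\zeta_i\le0$ which vanish on $B_i$ and equal $-1$ outside a compact subset of $B_i'$. Suppose that $u_i$ are continuous $\theta$-psh functions on $U\cap B_i'$, all within $c$ of one function $u^0$. Then $\max_i(u_i+3c\zeta_i)$ is continuous, $(\theta+Cc\,\omega_W)$-psh and within $c$ of $u^0$ on $U$. Indeed, the $i$-th term does not attain the maximum near $\partial B_i'$.

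(2) Apply this with $\theta=0$, taking for $u_i$ minus the logarithm of the Euclidean distance to the boundary of $U\cap B_i''$. This function is psh by Oka's lemma.

(3) In the $i$-th chart consider the function
\[
\sup_{|v|\le1}\varphi(z+e^\xi v)+C|e^\xi|+c(\log\delta-\operatorname{Re}\xi),\qquad \operatorname{Re}\xi<\log\delta .
\]
The pullback of $\theta$ by $(z,\xi)\mapsto z+e^\xi v$ differs from $\theta(z)$ by $O(|e^\xi|)$. So for large $C$ the complex Hessian of this function in $(z,\xi)$ is at least $-\theta(z)-C\delta\,dd^c|z|^2$. The function is independent of $\operatorname{Im}\xi$. Apply Kiselman's minimum principle \cite{Ki78} near each point, with $\theta$ replaced by a slightly larger form with constant coefficients. It shows that the infimum $u_i(z)$ over $\xi$ is $(\theta+C\delta\omega_W)$-psh. Changing $s$ by a bounded factor changes $c\log(\delta/s)$ by $O(c)$, so $|u_i-\varphi_{\delta,c}|\le Cc$. Now glue as above, with $U=W$.
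\end{proof}

We turn to the flow. Let $f$ be the Iitaka fibration, with $\ell K_X=f^*\mathcal O(1)$. We take $\omega_Y=\ell^{-1}dd^c\log|z|^2$ in homogeneous coordinates, and $\Omega$ with $dd^c\log\Omega=\chi$. With $\hat\omega_t=\chi+e^{-t}(\omega_0-\chi)$, the solution of \eqref{eq:CRF} is $\omega_t=\hat\omega_t+dd^c\varphi_t$, where
\begin{equation}\label{eq:potential}
\dot\varphi_t+\varphi_t=\log\frac{(\hat\omega_t+dd^c\varphi_t)^n}{e^{-kt}\Omega},\qquad\varphi_0=0 .
\end{equation}
For $m=n$ the following bounds are in \cite{Gill13,Sun26a}.

\begin{lemma}\label{lem:flow}
We have $|\varphi_t|\le C$, $\partial_t(\dot\varphi_t+\varphi_t)\le C$ and $C^{-1}e^{-kt}\Omega\le\omega_t^n\le Ce^{-kt}\Omega$.
\end{lemma}

\begin{proof}
By the maximum principle, $\varphi_t$ lies between the solutions of \eqref{eq:potential} for the K\"ahler initial metrics $\Lambda^{-1}\omega_X$ and $\Lambda\omega_X$. These are bounded by \cite{ST16}. The Chern scalar curvature $R$ satisfies $(\partial_t-\Delta_{\omega_t})R=|\Ric^C|^2+R\ge R^2/n+R$, so $R\ge-C$. Thus $u=\dot\varphi_t+\varphi_t$ satisfies $\dot u=-R-m\le C$. For $0<h\le t$ this gives
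\begin{equation}\label{eq:averages}
\frac1h\int_t^{t+h}u-Ch\le u(t)\le\frac1h\int_{t-h}^tu+Ch .
\end{equation}
For $h=1$ both integrals are bounded, because $\varphi_t$ is. Hence $|u|\le C$.
\end{proof}

\section{Estimates along the fibers}\label{sec:fibers}

Let $(W,\omega_W)$ be a connected compact K\"ahler manifold and let $F:W\to\PP^N$ be holomorphic, with image $S$. Let $S'\subsetneq S$ be a subvariety such that $S\setminus S'$ is smooth and $F$ is a submersion over it. Put
\[
\tau(y)=1+\log^+\frac1{d(y,S')},
\]
with $\tau=1$ if $S'$ is empty.

\begin{lemma}\label{lem:skoda}
There is a constant $C$ with the following property. Let $y\in S\setminus S'$, let $\Sigma$ be a connected component of $F^{-1}(y)$, and let $u$ be a continuous $\omega_W$-psh function on $\Sigma$. Then for all $\lambda\ge1$,
\[
\vol_\Sigma\Big\{u<\sup_\Sigma u-C\big(\lambda+\tau(y)\big)\Big\}\le e^{-\lambda}.
\]
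\end{lemma}

\begin{proof}
We may assume that $l=\dim\Sigma\ge1$. By Richberg's theorem applied to $u/2$, we may also assume that $u$ is smooth. The volume of $\Sigma$ is bounded above because $\omega_W$ is closed, and below by Lelong's inequality. Testing $dd^cu\ge-\omega_W$ against $\min\{(u-a)_+,L\}\,\omega_W^{l-1}$ gives
\begin{equation}\label{eq:energy}
\int_{\{a<u<a+L\}}|\nabla u|^2\le CL\qquad(a\in\R,\ L>0).
\end{equation}

\smallskip
\textbf{Step 1: a crude Poincar\'e inequality.}
By the {\L}ojasiewicz inequality, at each $x\in\Sigma$ some minor of $dF$ of order $\dim S$ has modulus at least $e^{-C\tau}$. By the implicit function theorem there is a radius $r=e^{-C\tau}$ such that, in the ball of radius $r$ about any of its points, $\Sigma$ is a graph of small slope over its tangent space. We can cover $\Sigma$ by at most $e^{C\tau}$ balls of radius $r/10$. Since $\Sigma$ is connected, any two of them are joined by a chain of such balls. Summing the Euclidean Poincar\'e inequalities along the chains gives
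\begin{equation}\label{eq:poincare}
\inf_{c\in\R}\int_\Sigma|v-c|\le e^{C\tau}\int_\Sigma|\nabla v|
\end{equation}
for every Lipschitz function $v$.

\smallskip
\textbf{Step 2: concentration near boundedly many values.}
We claim that there is a set $\mathcal A\subset\R$ with at most $C$ elements such that
\begin{equation}\label{eq:levels}
\vol_\Sigma\{d(u,\mathcal A)>C\lambda\}\le Ce^{-\lambda}\qquad(\lambda\ge1).
\end{equation}

By Bishop's theorem \cite{Bi64}, every Hausdorff limit $\Sigma_0$ of the manifolds $\Sigma$ is an analytic set of pure dimension $l$. At a point of $\Sigma_0$ choose generic linear coordinates. For each coordinate projection $\pi$ onto $\C^l$ there is then a product of balls $B'\times B''$ with $\Sigma_0\cap(\overline{B'}\times\partial B'')=\emptyset$. This condition persists for $\Sigma$ close to $\Sigma_0$. By compactness we obtain a fixed finite collection of charts such that each $\Sigma$ is covered by open sets of the form $\bigcap_\pi(\frac12B'\times B'')$, for which all the maps $\pi:\Sigma\cap(B'\times B'')\to B'$ are branched coverings. Their degrees are bounded by the volume bound. On each such open set, the volume form of $\Sigma$ is at most $C\sum_\pi\pi^*dV$.

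Fix one of these coverings and a bounded smooth local potential $\phi$ of $\omega_W$. Let $u_1\ge u_2\ge\cdots$ be the values of $u+\phi$ on the fibers of $\pi$, counted with multiplicity. These functions are continuous on $B'$ and locally Lipschitz off the branch locus. Since $\pi^*dd^c|z|^2\le C\omega_W$, \eqref{eq:energy} gives
\[
\int_{\{a<u_j<a+L\}}|\nabla u_j|^2\,dV\le CL\qquad(L\ge1).
\]
In particular $u_j\in W^{1,2}(B')$. Let $a_j$ be a median of $u_j$. Apply the Sobolev-Poincar\'e inequality, with an exponent $q>2$, to $\min\{(u_j-a_j)_\pm,L\}$. It shows that $\{|u_j-a_j|\ge L\}$ has measure at most $CL^{-q/2}$. Hence $\|u_j-a_j\|_{L^1(B')}\le C$.

The sum $u_1+\dots+u_j$ is psh. Indeed it is continuous, and off the branch locus it is locally a maximum of psh functions. So $s_j=\sum_{i\le j}(u_i-a_i)$ is a psh function with bounded $L^1$ norm. By the uniform Skoda estimate, $\int_{\frac12B'}e^{|s_j|/C}dV\le C$. The same bound follows for $u_j-a_j=s_j-s_{j-1}$. This proves \eqref{eq:levels}, with $\mathcal A$ the set of all the medians $a_j$.

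\smallskip
\textbf{Step 3: conclusion.}
Let $b$ be a median of $u$ on $\Sigma$. Since $\mathcal A$ has boundedly many elements, some interval $[a,a+1]\subset[b,b+C'\lambda]$ lies at distance more than $C\lambda$ from $\mathcal A$. Let $v=\min\{(u-a)_+,1\}$. By \eqref{eq:energy}, \eqref{eq:levels} and the Cauchy-Schwarz inequality, $\int_\Sigma|\nabla v|\le Ce^{-\lambda/2}$. Since $v$ vanishes on half of $\Sigma$, \eqref{eq:poincare} gives $\vol_\Sigma\{u\ge b+C'\lambda\}\le e^{C\tau-\lambda/2}$. The same argument applies below $b$. After renaming $\lambda$ we have
\[
\vol_\Sigma\{|u-b|>C(\lambda+\tau)\}\le e^{-\lambda}\qquad(\lambda\ge1).
\]
Consequently the average of $(u-b)_+$ over any of the balls in Step 1 is at most $C\tau$. The sub-mean value inequality gives $\sup_\Sigma u\le b+C\tau$, which finishes the proof.
\end{proof}

We first apply this to the fibration $f$. Let $\Theta=f_*(\omega_X^{k+1})$, a closed positive $(1,1)$-form on $Y^\circ$. After increasing the constant $A$ in \eqref{eq:WP}, there is an $A\chi$-psh function $\sigma\le0$ on $X$ such that
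\begin{equation}\label{eq:sigma}
\Theta\le A\omega_Y+dd^c\sigma\quad\text{on }Y^\circ .
\end{equation}
To see this, take a projective resolution $\pi:Y'\to Y$ which is an isomorphism over $Y^\circ$. Pushing forward from a smooth model of $X$ over $Y'$ extends $\Theta$ to a closed positive current $\Theta'$ on $Y'$. For large $A$ the class $A\{\pi^*\omega_Y\}-\{\Theta'\}$ is big, so it contains a positive current $\Theta''$. Write $\Theta'+\Theta''=A\pi^*\omega_Y+dd^c\sigma$ with $\sigma\le0$. The pullback of $\sigma$ to $X^\circ$ is $A\chi$-psh and bounded above, so it extends to $X$. By Skoda's theorem, $e^{-\gamma\sigma}$ is integrable on $X$ for small $\gamma>0$.

\begin{proposition}\label{prop:descend}
Let $\varphi$ be smooth and $\theta_\eta$-psh, with $|\varphi|\le K$. There is a $\chi$-psh function $w$ such that
\[
\big|\{|w-\varphi|>C_K\eta\lambda\}\big|\le e^{-\lambda}\qquad\text{for all }\lambda\ge1 .
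\]
\end{proposition}

\begin{proof}
The fiber average $\bar\varphi=f_*(\varphi\,\omega_X^k)$ satisfies $dd^c\bar\varphi\ge-\omega_Y-\Lambda\eta\Theta$ on $Y^\circ$. By \eqref{eq:sigma}, the function
\[
w=\frac{\bar\varphi+\Lambda\eta\sigma}{1+\Lambda A\eta}
\]
is $\chi$-psh on $X^\circ$. It is bounded above, so it extends to $X$.

Define $\tau$ using $S'=D$. Outside a set of measure $e^{-\lambda}/2$ we have $\tau\circ f\le C\lambda$ and $\sigma\ge-C\lambda$. In this region the {\L}ojasiewicz inequality gives $\Omega\le e^{C\lambda}\chi^m\wedge\omega_X^k$. On each fiber, $\varphi/(\Lambda\eta)$ is $\omega_X$-psh. Apply \cref{lem:skoda} with $\lambda$ replaced by a large multiple of $\lambda$, and use Fubini's theorem. We find that $|\varphi-\bar\varphi|\le C\eta\lambda$ outside a further set of measure $e^{-\lambda}/2$. The assertion follows.
\end{proof}

The second application concerns all fibers, including the singular ones.

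\begin{proposition}\label{prop:izumi}
Let $W$ be a compact K\"ahler manifold and let $F:W\to\PP^N$ be holomorphic with connected fibers. There is $C_F\ge1$ with the following property. If $U\subsetneq W$ is a locally pseudoconvex open set which is a union of fibers, then
\[
x\in U,\quad d(F(x),F(x'))\le\delta_U(x)^{C_F}\quad\Longrightarrow\quad\delta_U(x')\ge\delta_U(x)^{C_F}.
\]
\end{proposition}

\begin{proof}
Write $s=\delta_U(x)\le e^{-1}$. For a subvariety $S\subset F(W)$ consider the following two assertions, each with a constant independent of $U$, $x$ and $x'$.
\begin{enumerate}
\item[$(\mathrm a_S)$] If $F(x)=F(x')\in S$, then $\delta_U(x')\ge s^{C}$.
\item[$(\mathrm b_S)$] If $d(F(x),F(x'))+d(F(x),S)\le s^{C'}$, then $\delta_U(x')\ge s^{C'}$.
\end{enumerate}
The first implies the second. Indeed, for large $C'$, \eqref{eq:loj} provides points $x_1,x_1'$ in one fiber over $S$, within distance $s^{2C}/2$ of $x$ and $x'$. We may assume $C\ge1$. Then $\delta_U(x_1)\ge s/2\ge s^2$, so $\delta_U(x_1')\ge s^{2C}$, and so $\delta_U(x')\ge s^{2C}/2$. Since the proposition is $(\mathrm b_{F(W)})$, it suffices to prove $(\mathrm a_S)$ for every $S$.

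We use induction on $\dim S$ and may assume that $S$ is irreducible. Let $W_i$ be K\"ahler resolutions of the irreducible components of $F^{-1}(S)$. Choose a subvariety $S'\subsetneq S$ which contains the singular points of $S$, the images of those $W_i$ that do not dominate $S$, and the critical values of the other maps $W_i\to S$. Let $y=F(x)=F(x')\in S$. If $d(y,S')\le s^{C'}$, we apply $(\mathrm b_{S'})$. Otherwise $\tau(y)\le C|\log s|$.

In this case $F^{-1}(y)$ is the union of the images of the connected components $\Sigma$ of the fibers of the $W_i$ over $y$, and their number is bounded. Let $u$ be the function in \cref{lem:reg}(2). Since $F^{-1}(y)\subset U$, it pulls back to a continuous $C\omega_{W_i}$-psh function on each $\Sigma$. Suppose that $\delta_U\ge s'$ at one point of $\Sigma$, where $s'\le s$. Then $u\le|\log s'|+C$ on a ball of radius $s'/C$ about that point. By Lelong's inequality this ball meets $\Sigma$ in a set of volume at least $(s')^{C}$. Applying \cref{lem:skoda} with $\lambda=C|\log s'|$ gives $\sup_\Sigma u\le C|\log s'|$. That is, $\delta_U\ge(s')^C$ on all of $\Sigma$. Since $F^{-1}(y)$ is connected, we get from $x$ to $x'$ in a bounded number of such steps.
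\end{proof}

\section{H\"older estimates for the potential}\label{sec:holder}

Throughout this section we work in the setting of \cref{thm:holder}. After scaling, we may assume that $\omega_Y=dd^c\log|z|^2$.

\subsection{H\"older estimate on the base}

We use H\"ormander's theorem in the following form \cite{Dem82}. Let $M$ be a Stein manifold with a smooth volume form $dV$ and a K\"ahler form $\omega'$. Let $\phi$ be quasi-psh with $dd^c\phi+\Ric(dV)\ge\omega'$. For every $\bar\partial$-closed $(0,1)$-form $\xi$ there is a solution of $\bar\partial v=\xi$ with
\begin{equation}\label{eq:hormander}
\int_M|v|^2e^{-\phi}dV\le\int_M|\xi|^2_{\omega'}e^{-\phi}dV,
\end{equation}
provided the right-hand side is finite.

\begin{proposition}\label{prop:base}
Let $\psi$ be $\chi$-psh, with $|\psi|\le K$, and $\chi$-stable with constant $Q$. Then $|\psi(y)-\psi(y')|\le Cd_Y(y,y')^\alpha$ on $Y$, where $C,\alpha>0$ depend on $\psi$ only through $K$ and $Q$.
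\end{proposition}

\begin{proof}
Let $\hat Y\subset\C^{N+1}$ be the affine cone over $Y$, and let $\hat X\subset X\times\C^{N+1}$ be the total space of $f^*\mathcal O(-1)$. The closure $W$ of $\hat X$ in $X\times\PP^{N+1}$ is a $\PP^1$-bundle over $X$, hence a compact K\"ahler manifold. The projection $F:W\to\PP^{N+1}$ has connected fibers, and its fiber over $z\in\hat Y\setminus\{0\}$ is $X_{[z]}$. Let $\hat\Omega$ be the smooth volume form on $\hat X$ given by $\Omega$ and the Lebesgue measure on each line, and let $\hat\mu=F_*\hat\Omega$. By \eqref{eq:WP}, on the punctured cone $\hat Y^\circ$ over $Y^\circ$ we have
\begin{equation}\label{eq:ric-cone}
\Ric(\hat\mu)\ge-(A+1)\,dd^c\log|z|^2 .
\end{equation}

Fix $z_0\in\hat Y$ with $|z_0|=1$, and write $B_r=\{z\in\hat Y:|z-z_0|<r\}$. The function
\[
\Psi(z)=\log|z|^2+\psi([z])-\psi([z_0])
\]
is psh on $\hat X$. For $0<a\le2K+2$ consider the Hartogs domain
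\[
U=\{\Psi<a\}\subset\hat Y,\qquad \hat U=F^{-1}(U).
\]
The set $\hat U$ is locally pseudoconvex in $W$. Each line of $\hat Y$ meets $U$ in a disc with radius between $C^{-1}$ and $C$. Holomorphic functions on $\hat U$ are constant on the fibers of $F$. All constants below are independent of $z_0$ and $a$.

\smallskip
\textbf{Step 1: an upper bound for holomorphic functions.}
We claim that every holomorphic function $h$ on $\hat U$ satisfies
\begin{equation}\label{eq:bergman}
|h(z_0)|\le Ca^{-C}\int_{\hat U}|h|\,\hat\Omega .
\end{equation}
Assume that the integral equals one. Expand $h=\sum_{j\ge0}h_j$ along the lines, so that $h_j$ is a section of $f^*\mathcal O(j)$. Let $b_j=|h_j|e^{-j(\Psi-a)/2}$. This is a function on $X$, namely the modulus of $h_j$ on the boundary of each disc. Cauchy's inequality gives $\int_Xb_j\,\Omega\le C(j+1)$.

If $j\ge1$ and $h_j\ne0$, the function $w_j=\psi+\frac2j\log b_j$ is $\chi$-psh. Put $\eps=2(Q+2)j^{-1}\log j$. For all $j$ beyond a uniform bound,
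\[
|\{w_j\ge\psi+\eps\}|=|\{b_j\ge j^{Q+2}\}|\le Cj^{-Q-1}\le\eps^Q .
\]
Stability gives $b_j\le j^{Q(Q+2)}$ on $X$. For the remaining $j$ we have $b_j\le C$, by equivalence of norms on a finite-dimensional space. Thus $|h(z_0)|\le C\sum_j(j+1)^Ce^{-ja/2}$, which proves \eqref{eq:bergman}.

\smallskip
\textbf{Step 2: construction of a weight.}
Let $\delta=\delta_{\hat U}$, and let $u$ be given by \cref{lem:reg}(2). On $U\cap\hat Y^\circ$ let $\bar u$ be the average of $u$ over the fibers of $F$ with respect to $\omega_X^k$. Then $dd^c\bar u\ge-C_0(\Theta+dd^c|z|^2)$ for a fixed constant $C_0$. By \eqref{eq:sigma},
\[
\bar u+\Gamma\ \text{ is psh},\qquad\text{where }\Gamma=C_0\big(\sigma+A\log|z|^2+|z|^2\big).
\]

Let $\Psi'=\max\{\Psi-a,-1\}$. If $x\in\hat U$ and $\delta(x)<s$ with $s$ small, then $\sup_{B(x,s)}\Psi'\ge0$. So either $\Psi'(x)>-s^{1/4}$, or $\sup_{B(x,s)}\Psi'-\Psi'(x)\ge s^{1/4}$. The first condition confines $x$ to a thin annulus in each line, and the second is controlled by \cref{lem:reg}(1). Hence $\hat\Omega(\hat U\cap\{\delta<s\})\le Cs^{1/4}$. By \cref{prop:izumi}, $\bar u\circ F\le C_F|\log\delta|+C$. We can therefore fix a small $\gamma\in(0,1)$ such that
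\begin{equation}\label{eq:integrable}
\int_Ue^{\gamma\bar u}\hat\mu\le C,\qquad\int_Xe^{-\gamma C_0\sigma}\Omega<\infty .
\end{equation}
Put $\nu=e^{-\gamma\Gamma}\hat\mu$. For small $r$ we have $C^{-1}r^{2n+2}\le\nu(B_r)\le Cr^2$. So if we define $b(r)$ by $\nu(B_r)=r^{2b(r)}$, then
\begin{equation}\label{eq:b}
0\le b(r)\le n+2\qquad(r\le r_0).
\end{equation}
Note that $b(r)$ does not depend on $a$.

\smallskip
\textbf{Step 3: a peak function at a good scale.}
Set $\beta=\gamma/(16C_F)$, and let $L$ be a large uniform constant, to be chosen. Call $r\le r_0$ \emph{good} if
\[
b(r^L)\le b(r)+\beta/2 .
\]
Let $R$ be the distance from $z_0$ to $\hat Y\setminus U$. We claim that, if $r=R^2$ is good and $r_0$ is small, then
\begin{equation}\label{eq:claim}
a\le CR^{1/C}.
\end{equation}

On $F^{-1}(B_r)$ we have $C^{-1}R\le\delta\le CR^{1/C_F}$. The first inequality holds because $F$ is Lipschitz, and the second follows from \cref{prop:izumi}. Hence
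\begin{equation}\label{eq:weight-near}
C^{-1}r\le e^{-\gamma\bar u}\le Cr^{8\beta}\quad\text{on }B_r\cap\hat Y^\circ .
\end{equation}
Choose a nonconstant homogeneous polynomial $P$ which vanishes on $D$ but not on $Y$. Then $M=U\setminus\{P=0\}$ is a locally pseudoconvex open subset of a smooth affine variety, so it is Stein. On $M$ define
\[
\phi=(A+1)\log|z|^2+\gamma(\bar u+\Gamma)+(b(r)+\beta)\log|z-z_0|^2+\beta\log(r^2+|z-z_0|^2).
\]
By \eqref{eq:ric-cone}, $dd^c\phi+\Ric(\hat\mu)\ge\omega':=\beta\,dd^c\log(r^2+|z-z_0|^2)$. Let $\vartheta$ be a standard cutoff function supported in $B_r$ and equal to one on $B_{r/2}$. Then $|\bar\partial\vartheta|_{\omega'}\le C$. By \eqref{eq:hormander} and \eqref{eq:weight-near}, we can solve $\bar\partial v=\bar\partial\vartheta$ with
\begin{equation}\label{eq:v}
\int_M|v|^2e^{-\phi}\hat\mu\le Cr^{8\beta}\,r^{-2b(r)-4\beta}\,\nu(B_r)=Cr^{4\beta}.
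\end{equation}
Since $\phi\le\gamma\bar u+C$, the holomorphic function $h=\vartheta-v$ satisfies $\int_M|h|^2e^{-\gamma\bar u}\hat\mu\le Cr^{4\beta}$. Its pullback is locally square integrable on $\hat U$, so it extends holomorphically to $\hat U$. By \eqref{eq:integrable} and \eqref{eq:weight-near},
\begin{equation}\label{eq:h}
\int_{\hat U}|h|\,\hat\Omega\le Cr^{2\beta},\qquad\int_{F^{-1}(B_r)}|h|^2\,\hat\Omega\le Cr^{-1}.
\end{equation}

Next we show that $|h(z_0)|\ge1/2$. On $B_{r^L}\cap M$ we have $v=1-h$ and $e^{-\phi}\hat\mu\ge C^{-1}r^{1-2L(b(r)+\beta)}\nu$. Since $r$ is good, \eqref{eq:v} gives
\[
\inf_{B_{r^L}}|1-h|^2\le Cr^{2L(b(r)+\beta-b(r^L))-1}\le Cr^{L\beta-1}.
\]
By \eqref{eq:h} and the Cauchy estimates, $|\nabla h|\le Cr^{-n-3}$ on $F^{-1}(B_{r/2})$. By \eqref{eq:loj}, any two points of $F^{-1}(B_{r^L})$ lie within $Cr^{L/C}$ of a common fiber, and $h$ is constant on that fiber. So the oscillation of $h$ on $B_{r^L}$ is at most $Cr^{L/C-n-3}$. We now fix $L$ so large that both exponents are at least one. Then $|h(z_0)|\ge1/2$ for small $r_0$. Together with \eqref{eq:bergman} and \eqref{eq:h}, this gives $1\le Ca^{-C}r^{2\beta}$, which is \eqref{eq:claim}.

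\smallskip
\textbf{Step 4: conclusion.}
For small $R$ let $H(R)=\sup_{B_R}\Psi$, and take $a=H(R)$. The function $\Psi$ is upper semicontinuous and strictly increasing along rays. Hence $a>0$, and the distance from $z_0$ to $\{\Psi\ge a\}$ is exactly $R$. Step 3 shows that $H(R)\le CR^{1/C}$ whenever $R^2$ is good.

Let $J=\lceil2(n+2)/\beta\rceil$. By \eqref{eq:b}, for every small $R$ at least one of the numbers $R^{2L^j}$, $0\le j\le J$, is good. Since $H$ is increasing, $H(R^{L^J})\le CR^{1/C}$. Thus $H(R)\le CR^\alpha$ for all small $R$. Since $z_0$ was arbitrary, the proposition follows.
\end{proof}

\subsection{Comparison with a function on the base}

Let $\varphi$ be as in \cref{thm:holder}, and let $Q$ be its stability constant from \cref{lem:stable}. Set $T=1+|\log\eta|$ and
\[
\psi=\sup\{w:\ w\text{ is $\chi$-psh and }w\le\varphi\}.
\]
Then $\psi$ is $\chi$-psh and $\inf_X\varphi\le\psi\le\varphi$. We now prove \eqref{eq:intro-key}.

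\begin{proposition}\label{prop:rate}
We have $\|\psi\|_{C^\alpha(X)}\le C$ and $0\le\varphi-\psi\le C\eta T$.
\end{proposition}

\begin{proof}
The function $\psi$ is $\chi$-stable with constant $Q$. Indeed, let $w$ be $\chi$-psh with $|\{w\ge\psi+\eps\}|\le\eps^Q$. Then $w$ is $\theta_\eta$-psh and $|\{w\ge\varphi+\eps\}|\le\eps^Q$. So $w-Q\eps\le\varphi$, and therefore $w-Q\eps\le\psi$. The first assertion now follows from \cref{prop:base}.

Let $w$ and $C_K\ge1$ be given by \cref{prop:descend}. Put $M=\max\{Q,1+2n/\alpha\}$, $\lambda=MT$ and $\eps=2C_K\eta\lambda$. If $\eps>1/Q$, the second assertion is trivial. Otherwise
\[
|\{w\ge\varphi+\eps\}|\le e^{-\lambda}\le\eta^M\le\eps^Q,
\]
and as before $w\le\psi+Q\eps$. Hence $\varphi\le\psi+C\eta T$ outside a set of measure $\eta^M$. Apply the sub-mean value inequality to $\varphi$ on a coordinate ball of radius $r=C^{-1}\eta^{1/\alpha}$ about any point $x$. It gives
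\[
\varphi(x)\le\psi(x)+Cr^\alpha+C\eta T+Cr^{-2n}\eta^M\le\psi(x)+C\eta T.\qedhere
\]
\end{proof}

\subsection{H\"older estimate on the total space}

\begin{proof}[Proof of \cref{thm:holder}]
Let $H(r)=\sup_x\big(\sup_{B(x,r)}\varphi-\varphi(x)\big)$. By \cref{prop:rate},
\begin{equation}\label{eq:large-scales}
H(r)\le Cr^\alpha+C\eta T .
\end{equation}
For small scales we follow the scheme of \cite{DDG14}, using $\psi$ to restore positivity. Let $0<c\le c_0\eta$, where $c_0$ is a small uniform constant, and let $\delta=c^{2Q+4}$. Let $\Phi$ be given by \cref{lem:reg}(3) with $\theta=\theta_\eta$. Since $\theta_\eta+dd^c\psi\ge\eta\omega_0$, the function
\[
w=(1-\eps)\Phi+\eps\psi,\qquad\eps=C_1c/\eta\le1/2,
\]
is $\theta_\eta$-psh for a suitable uniform $C_1$. As $\psi\le\varphi$, we have $w(x)\le\sup_{B(x,\delta)}\varphi+Cc$. By \cref{lem:reg}(1),
\[
|\{w\ge\varphi+(C+1)c\}|\le C\delta^{1/2}/c\le c^Q .
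\]
Stability gives $w\le\varphi+Cc$. By \cref{prop:rate},
\[
\varphi_{\delta,c}-\varphi\le Cc+2\eps(\varphi-\psi)\le C_2cT .
\]
Let $s$ attain the infimum in the definition of $\varphi_{\delta,c}(x)$. Both $\sup_{B(x,s)}\varphi-\varphi(x)$ and $c\log(\delta/s)$ are nonnegative, so both are at most $C_2cT$. Therefore
\begin{equation}\label{eq:small-scales}
H(\delta e^{-C_2T})\le C_2cT .
\end{equation}

Fix a large uniform $C_3$. If $r\le e^{-C_3T}$, take $\delta=r^{1/2}$. Then $c\le c_0\eta$, $r\le\delta e^{-C_2T}$ and $T\le|\log r|$. So \eqref{eq:small-scales} gives $H(r)\le Cr^{1/(4Q+8)}|\log r|$. If $r\ge e^{-C_3T}$, then $\eta T\le Ce^{-T/2}\le Cr^{1/(2C_3)}$, and we use \eqref{eq:large-scales}. In both cases $H(r)$ is bounded by a uniform multiple of a fixed positive power of $r$.
\end{proof}

\section{Proof of the diameter, volume and Green function estimates}\label{sec:end}

\begin{proof}[Proof of \cref{thm:main}]
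It suffices to consider $t\ge1$. Assume first that $m\ge1$. By \cref{lem:flow}, we can apply \cref{thm:holder} to $\omega_t/(1-e^{-t})$ with $\eta=1/(e^t-1)$. So $\|\varphi_t\|_{C^{2\alpha}}\le C$ for some $0<\alpha<1/2$. Let $\xi$ be a standard cutoff function for $B(x,r)\subset B(x,2r)$. Then
\[
\int_X\xi\,\omega_t\wedge\omega_X^{n-1}=\int_X\xi\,\hat\omega_t\wedge\omega_X^{n-1}+\int_X(\varphi_t-\varphi_t(x))\,dd^c\xi\wedge\omega_X^{n-1}.
\]
Together with \cref{lem:flow}, this gives
\begin{equation}\label{eq:morrey}
r^2\fint_{B(x,r)}\tr_{\omega_X}\omega_t\le Cr^{2\alpha},\qquad C^{-1}\omega_X^n\le\mm_t\le C\omega_X^n,
\end{equation}
for all $x$ and $r\le\diam(X,\omega_X)$. If $m=0$, then $e^t\omega_t$ converges smoothly to a Hermitian metric \cite{Gill11}, and \eqref{eq:morrey} is immediate.

\smallskip
(1) We argue as in \cite[Theorem 4.1]{Li21}. The Lipschitz function $g=d_t(x_0,\cdot)$ satisfies $|\nabla g|^2_{\omega_X}\le C\tr_{\omega_X}\omega_t$ almost everywhere. By \eqref{eq:morrey} and Morrey's lemma, its $C^\alpha$ seminorm is bounded. Thus $d_t\le Cd_0^\alpha$. The ball $B_{\omega_t}(x,r)$ therefore contains $B(x,C^{-1}r^{1/\alpha})$, and the volume estimate follows from \eqref{eq:morrey}.

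\smallskip
(2) Let $u$ be smooth, let $\bar u$ be its average with respect to $\omega_X^n$, and let $r_j=2^{-j}\diam(X,\omega_X)$. We have $|\nabla u|^2_{\omega_X}\le C(\tr_{\omega_X}\omega_t)|\nabla u|_{\omega_t}^2$. The Riesz potential estimate for $\omega_X$, the Cauchy-Schwarz inequality and \eqref{eq:morrey} give
\[
|u(x)-\bar u|\le C\sum_{j\ge0}r_j\fint_{B(x,r_j)}|\nabla u|_{\omega_X}\le C\sum_{j\ge0}r_j^\alpha\Big(\fint_{B(x,r_j)}|\nabla u|^2_{\omega_t}\Big)^{1/2}.
\]
Averaging over balls of radius $r$ maps $L^1$ to $L^q$ with norm at most $Cr^{-2n(1-1/q)}$. Fix $q>1$ with $n(1-1/q)<\alpha$. The series then converges in $L^{2q}$, and
\[
\|u-\bar u\|_{L^{2q}(\mm_t)}^2\le C\int_X|\nabla u|^2_{\omega_t}\,\mm_t .
\]
Replacing $\bar u$ by the $\mm_t$-average only changes $C$. This is the Sobolev inequality.

Let $H_s(x,y)$ be the heat kernel of $\Delta_{g_t}$ with respect to $\mm_t$. By the argument of Nash and Cheng--Li \cite{CL81}, the Sobolev inequality implies $|H_s-1|\le Cs^{-q'}$ for all $s>0$, where $q'=q/(q-1)>1$. Now $G_t=\int_0^\infty(H_s-1)\,ds$ and $H_s\ge0$, so $G_t\ge-C$. Since $H_s(x,\cdot)$ has integral one,
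\[
\|H_s(x,\cdot)\|_{L^{1+\eps}(\mm_t)}\le Cs^{-q'\eps/(1+\eps)}\qquad(s\le1).
\]
For small $\eps$ this is integrable in $s$, which gives the $L^{1+\eps}$ bound for $G_t$.

\smallskip
(3) By (1), the functions $d_t$ are equicontinuous on $X\times X$. Let $d$ be a uniform limit along a sequence of times tending to infinity. Let $\pi:\Sigma\to X$ be a K\"ahler resolution of an irreducible component of a fiber of $f$, of dimension $l\ge1$. Since $\pi^*\chi=0$, the function $g_t=d_t(x_0,\pi(\cdot))$ satisfies
\[
\int_\Sigma|\nabla g_t|^2\,\omega_\Sigma^l\le C\int_\Sigma\pi^*\omega_t\wedge\omega_\Sigma^{l-1}=Ce^{-t}\int_\Sigma\pi^*\omega_0\wedge\omega_\Sigma^{l-1}\longrightarrow0 .
\]
So $d(x_0,\cdot)$ is constant on $\pi(\Sigma)$. The fibers are connected, hence $d$ descends to $Y$. Finally, (1) and \eqref{eq:loj} give $d\le Cd_Y^{\alpha/C}$. We decrease $\alpha$ accordingly.
\end{proof}

\section{Identification of the limit}\label{sec:limit}

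\subsection{Convergence away from the singular fibers in Kodaira dimension one}

Assume $m=1$ and $n\ge2$. Then $Y$ is a smooth curve and $D$ is finite. Adding a point to $D$ if necessary, we assume that it is nonempty. For $y\in Y^\circ$, let $\Omega_y$ be the probability volume form on $X_y$ determined by $\Omega=\Omega_y\wedge f^*\mu$. By Tosatti--Weinkove \cite{TW10} there are a unique number $\cc(y)>0$ and a unique function $\rho_y$ such that $\omega_0|_{X_y}+dd^c\rho_y$ is a Hermitian metric with
\begin{equation}\label{eq:fiber-CY}
(\omega_0|_{X_y}+dd^c\rho_y)^{n-1}=\cc(y)\,\Omega_y,\qquad\int_{X_y}\rho_y\,\omega_X^{n-1}=0 .
\end{equation}
By the implicit function theorem, $\cc$ is smooth on $Y^\circ$ and the $\rho_y$ define a smooth function $\rho$ on $X^\circ$. Comparing with the Calabi-Yau metrics in the classes $\Lambda^{\pm1}\{\omega_X|_{X_y}\}$ by the maximum principle, we get $\Lambda^{1-n}\le\cc\le\Lambda^{n-1}$. (If $n=1$ we set $\cc=1$, and \cref{thm:GH}(1) is a case of \cref{thm:GH}(2).)

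The measure $\mu$ has $L^p$ density for some $p>1$ \cite{ST12}. So there is a unique continuous $\omega_Y$-psh function $\varphi_\infty$ on $Y$, smooth on $Y^\circ$, with
\[
\omega_\infty:=\omega_Y+dd^c\varphi_\infty=\frac{e^{\varphi_\infty}\mu}{n\,\cc};
\]
see \cite{EGZ09}. The metric $\omega_{can}$ solves the same equation with constant $\cc$. Hence the two metrics are uniformly equivalent, and \eqref{eq:WP} gives the formula for $\Ric(\omega_\infty)$ in \cref{thm:GH}. If $n=2$, then $\cc(y)=\int_{X_y}\omega_0$. If moreover $dd^c\omega_0=0$, this is a bounded harmonic function on $Y^\circ$. It is then constant, and $\omega_\infty=\omega_{can}$.

In this subsection we put $\eta=e^{-t}$ and omit pullbacks by $f$. The symbol $o(\cdot)$ refers to $t\to\infty$ and is uniform on compact subsets of $X^\circ$. Define
\[
\beta=\omega_0-\chi+dd^c\rho,\qquad\omega_t^\sharp=\omega_\infty+\eta\beta,\qquad v=\varphi_t-\varphi_\infty-\eta\rho,
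\]
so that $\omega_t=\omega_t^\sharp+dd^cv$. The form $\beta$ is positive on the fibers. Hence for each $b>0$ the form $b\omega_\infty+\eta\beta$ is positive on a given compact subset of $X^\circ$ once $t$ is large. Since $\omega_\infty^2=0$, there is a smooth function $E$ on $X^\circ$ such that, for all $b\in\R$,
\begin{equation}\label{eq:model-volume}
(b\omega_\infty+\eta\beta)^n=(b+\eta E)\,\eta^{n-1}e^{\varphi_\infty}\Omega .
\end{equation}
Equation \eqref{eq:potential} becomes
\begin{equation}\label{eq:v-flow}
\dot v+v=\log\frac{(\omega_t^\sharp+dd^cv)^n}{(\omega_t^\sharp)^n}+\log(1+\eta E).
\end{equation}

\begin{lemma}\label{lem:C0}
We have $v=o(1)$ and $\dot v+v=o(1)$. In particular, $\omega_t^n=(1+o(1))(\omega_t^\sharp)^n$.
\end{lemma}

\begin{proof}
We use barriers as in \cite{ST07}. Choose $g\le0$ on $Y^\circ$ with $\omega_Y+dd^cg=0$ and $g\to-\infty$ at $D$. For small $\eps>0$ set
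\[
\varphi^\pm=(1\pm\eps)\varphi_\infty\mp\eps g+\eta\rho\pm(C\eps+C_\eps e^{-t}).
\]
Then $\hat\omega_t+dd^c\varphi^\pm=(1\pm\eps)\omega_\infty+\eta\beta$. Consider the region $\{g\ge-M/\eps\}\times[t_\eps,\infty)$, where $C$ and $M$ are large uniform constants and $t_\eps$ is large. By \eqref{eq:model-volume}, $\varphi^+$ is a supersolution and $\varphi^-$ is a subsolution of \eqref{eq:potential} there. Since $\varphi_t$ is bounded, we have $\varphi^-\le\varphi_t\le\varphi^+$ on the lateral boundary. The same holds at time $t_\eps$ if $C_\eps$ is large. By the maximum principle it holds throughout the region. Letting $t\to\infty$ and then $\eps\to0$ gives $v=o(1)$.

For fixed $h$, both averages in \eqref{eq:averages} now converge to $\varphi_\infty$. Letting $h\to0$ gives $\dot v+v=\dot\varphi_t+\varphi_t-\varphi_\infty=o(1)$.
\end{proof}

Let $y$ be a local coordinate on $Y^\circ$, and complete it to local coordinates $(y,z)$ on $X^\circ$. Near the fiber over a point $y_0$ we use the \emph{rescaled coordinates} $x=((y-y_0)/\sqrt\eta,z)$. In these coordinates $\omega_t^\sharp/\eta$ is uniformly positive and has bounded derivatives of every order. Let $\mathbb D_j$ be the disc $\{|y-y_0|\le j\sqrt\eta\}$.

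\begin{lemma}\label{lem:harmonic}
For each $y_0\in Y^\circ$ and large $t$ there is a harmonic function $h$ on $\mathbb D_3$ such that $v-h=o(\eta)$ on $f^{-1}(\mathbb D_3)$, locally uniformly in $y_0$.
\end{lemma}

\begin{proof}
Let $v_+(y)$ and $v_-(y)$ be the maximum and the minimum of $v$ on $X_y$. If a smooth function $q(y)$ touches $v_+$ from above, then $\omega_t^\sharp+dd^cq\ge\omega_t$ at some point of the fiber. By \eqref{eq:model-volume} and \cref{lem:C0}, this gives $dd^cq\ge-o(1)\omega_\infty$. If $q$ touches $v_-$ from below and $dd^cq\ge0$ there, then $0<\omega_t^\sharp+dd^cq\le\omega_t$ at some point of the fiber, so $dd^cq\le o(1)\omega_\infty$. Thus, in the viscosity sense,
\begin{equation}\label{eq:visc}
\Delta v_+\ge-o(1),\qquad\Delta v_-\le o(1).
\end{equation}
It suffices to prove that $v_+-v_-=o(\eta)$. By \eqref{eq:visc}, we can then take for $h$ the harmonic function equal to $v_-$ on $\partial\mathbb D_3$.

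Fix a relatively compact coordinate disc, and a point $y_1$ in a smaller concentric disc. Choose $\eps_t\to0$ so slowly that $v_+-v_-=o(\eps_t)$ on the disc. Let $y_0$ now denote a maximum point of $v_+-v_--\eps_t|y-y_1|^2$. Then $y_0-y_1=o(1)$ and $(v_+-v_-)(y_1)\le(v_+-v_-)(y_0)$. There is a real affine function $l(y)$ with
\[
v_+-v_-\le l+o(\eta)\ \text{ on }\mathbb D_3,\qquad(v_+-v_-)(y_0)=l(y_0).
\]
Let $h$ be harmonic and equal to $v_-$ on $\partial\mathbb D_3$. By \eqref{eq:visc}, the functions
\[
w_-=\frac{v-h}{\eta},\qquad w_+=\frac{h+l-v}{\eta}
\]
are both at least $-o(1)$ on $f^{-1}(\mathbb D_3)$. Their minima on $X_{y_0}$ add up to zero, so each of these minima is $o(1)$.

By \cref{lem:C0} and the arithmetic-geometric mean inequality, $\Delta_{\omega_t^\sharp/\eta}w_+\le o(1)$. Apply the weak Harnack inequality along chains of a bounded number of balls in the rescaled coordinates. It shows that $w_+\to0$ in measure on $f^{-1}(\mathbb D_2)$.

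For $w_-$ we use B{\l}ocki's form of the Alexandrov estimate \cite{Bl11}. Center the rescaled coordinates at a minimum point of $w_-$ on $X_{y_0}$. For a small fixed $\eps>0$ consider $u=w_-+\eps|x|^2$ on the unit ball. Let $P$ be the set of points at which $u$ has a supporting hyperplane of slope less than $\eps/4$. For large $t$ we have
\[
C^{-1}\eps^{2n}\le\int_P\det D^2u,\qquad w_-\le\eps\ \text{ on }P .
\]
On $P$ we have $D^2u\ge0$ and $0\le dd^cu\le\omega_t/\eta$. Hence $\det D^2u\le C\det(u_{i\bar j})^2\le C$ there, and $P$ has measure at least $C^{-1}\eps^{2n}$.

For large $t$ there is therefore a point over $\mathbb D_1$ at which $l/\eta=w_++w_-\le2\eps$. Since $l$ is affine and $l\ge-o(\eta)$ on $\mathbb D_3$, we have $l\ge\frac23l(y_0)-o(\eta)$ on $\mathbb D_1$. Hence $(v_+-v_-)(y_1)\le l(y_0)\le4\eps\eta$ for large $t$. As $\eps$ was arbitrary, the lemma follows.
\end{proof}

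We now use the following case of Y.~Wang's parabolic version \cite[Theorem 1.1]{Wang13} of Savin's small perturbation theorem \cite{Sa07}. Let $\mathcal F(M,x,s)$ be nondecreasing in the symmetric matrix $M$, with $\mathcal F(0,x,s)=0$. Assume that, for $\|M\|$ less than a fixed constant, $\mathcal F$ is uniformly elliptic, has bounded first derivatives, and has bounded second derivatives in $M$. Then there are $\eps_0,C>0$, depending only on these bounds, such that every solution of $\partial_su=\mathcal F(D^2u,x,s)$ on $B_1\times(-1,0]$ with $|u|\le\eps_0$ satisfies $\|u(\cdot,0)\|_{C^{2,1/2}(B_{1/2})}\le C$.

\begin{proposition}\label{prop:local}
We have $|\omega_t-\omega_t^\sharp|_{\omega_t^\sharp}=o(1)$. Consequently, on compact subsets of $X^\circ$, $\omega_t\to f^*\omega_\infty$ uniformly and $\omega_t\ge(1-o(1))f^*\omega_\infty$.
\end{proposition}

\begin{proof}
Fix a large time $t_0$ and a point over $y_0$. Let $\eta_0=e^{-t_0}$, and let $h$ be given by \cref{lem:harmonic} at time $t_0$. Use the rescaled coordinates of time $t_0$, centered at the given point. Put $t=t_0+\eta_0s$ for $-1\le s\le0$, and
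\[
w=\frac{e^{t-t_0}v-h}{\eta_0}.
\]
Then $w=o(1)$ at $s=0$, and $\partial_sw=e^{t-t_0}(\dot v+v)=o(1)$. So $w=o(1)$ on the unit cylinder. Equation \eqref{eq:v-flow} takes the form $\partial_sw=\mathcal F_0(D^2w,x,s)+E_0(x,s)$, where $\|E_0\|_{C^1}\le C\eta_0$ and
\[
\mathcal F_0(D^2w,x,s)=e^{\eta_0s}\log\frac{(\omega_t^\sharp/\eta_0+e^{-\eta_0s}dd^cw)^n}{(\omega_t^\sharp/\eta_0)^n}.
\]
Along the solution $\mathcal F_0=o(1)$. We may therefore replace $\mathcal F_0$ by $\max\{\mathcal F_0,-1\}$ and extend it by $-1$ outside the positive cone.

To remove the term $E_0$, add a real variable $x_0$ and set $\tilde w=w+\sqrt{\eta_0}\,(s+x_0^2/2)$. Then
\[
\partial_s\tilde w=\mathcal F_0(D_x^2\tilde w,x,s)+\big(1+E_0/\sqrt{\eta_0}\big)\,\partial_{x_0}^2\tilde w .
\]
This equation satisfies the hypotheses above, uniformly in $t_0$, and $\tilde w=o(1)$. So $w(\cdot,0)$ is bounded in $C^{2,1/2}(B_{1/2})$. By interpolation, $D^2w(0,0)=o(1)$, which is the first assertion. The others follow because $b\omega_\infty+\eta\beta>0$ for each $b>0$ and large $t$.
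\end{proof}

\subsection{Gromov-Hausdorff and spectral convergence}

\begin{proof}[Proof of \cref{thm:GH}]
If $m=n$, set $\omega_\infty=\omega_{can}$. In that case $f$ is crepant, so $D$ is the singular locus of $Y$, and $\omega_t\to f^*\omega_\infty$ smoothly on compact subsets of $X^\circ$ by \cite{Gill13}. Thus in both of the cases where Gromov-Hausdorff convergence is asserted, $D$ is finite and the last two conclusions of \cref{prop:local} hold. The metric completion of $(Y^\circ,\omega_{can})$ is homeomorphic to $Y$; see \cite{Song14} and \cite[Theorem 2.1]{LTZ26}. The same is then true for $\omega_\infty$. Let $d_\infty$ be the resulting distance on $Y$.

Let $d$ be any limit in \cref{thm:main}(3). It suffices to show that $d=d_\infty$. A smooth path in $Y^\circ$ lifts to $X^\circ$, and the $\omega_t$-length of the lift converges to the $\omega_\infty$-length of the path. So $d\le d_\infty$ on $Y^\circ$, and hence on $Y$ by continuity.

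For the reverse inequality we discard small neighborhoods of the points of $D$, as in \cite[Section 6]{Sun26b}. Fix $y_0\in Y$ and $\eps>0$. Choose a $1$-Lipschitz function $\xi:\R\to\R$ with $|\xi(s)-s|\le\eps$ which is constant near each of the finitely many numbers $d_\infty(y_0,p)$, $p\in D$. The function $g=\xi(d_\infty(y_0,f(\cdot)))$ is locally constant near $f^{-1}(D)$. Outside such a neighborhood we have $\omega_t\ge(1-o(1))f^*\omega_\infty$. So $g$ is $(1+o(1))$-Lipschitz on $(X,\omega_t)$. Therefore $d(y_0,y)\ge d_\infty(y_0,y)-2\eps$ for all $y$, and we let $\eps\to0$.

It remains to prove the spectral convergence when $m=n$, with no assumption on $D$. Let $\lambda_j(t)$, $j\ge0$, be the eigenvalues of $-\Delta_{g_t}$. Let $\lambda_j$ be the corresponding min-max values of the Dirichlet form of $\omega_{can}$ on $C_c^\infty(Y^\circ)$. Local smooth convergence gives $\limsup\lambda_j(t)\le\lambda_j$.

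Conversely, take orthonormal eigenfunctions for $\lambda_0(t),\dots,\lambda_j(t)$. Along a subsequence they converge locally smoothly on $X^\circ$. By \cref{thm:main}(2) they are bounded in $L^{2+2\eps}$, so no $L^2$ mass is lost near $f^{-1}(D)$. The limits are therefore orthonormal, and the Rayleigh quotient on their span is at most $\liminf\lambda_j(t)$. By \cite{Song14} there are cutoff functions with compact support in $Y^\circ$ which tend to one and whose Dirichlet energies tend to zero. Truncating the limits and multiplying by these cutoffs shows that they lie in the $W^{1,2}$ closure of $C_c^\infty(Y^\circ)$. Hence $\lambda_j\le\liminf\lambda_j(t)$. Finally, the Sobolev inequality passes to the limit and makes the embedding of this closure in $L^2$ compact. So the $\lambda_j$ are the eigenvalues of the Friedrichs Laplacian.
\end{proof}

\end{document}
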